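\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sk}{Sk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Quantum theta functions on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a consistent quantum scattering diagram on the space of measured foliations of a closed surface of genus at least two. Its walls are given by saddle connections and cylinders, and its theta functions compute the bracelets of the Kauffman bracket skein algebra. The link between the two is a quantum trace attached to each saddle-free holomorphic quadratic differential, for which we prove the framed wall-crossing formula. It follows that every coefficient of a bracelet is a character of $SL_2$, and that the bracelets are the atomic elements of the skein algebra.
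\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Scattering diagrams equip cluster algebras with canonical bases of theta functions \cite{GHKK}. Davison and Mandel \cite{DM} proved that quantum theta functions are positive and atomic, and conjectured that their coefficients are characters of $SL_2$. For marked surfaces, Mandel and Qin \cite{MQ} identified these bases with the bracelets of Fock--Goncharov and Thurston. In physics the coefficients are the framed BPS indices of Gaiotto--Moore--Neitzke \cite{GMN}.

All of this starts from an ideal triangulation, and a closed surface has none. The present paper builds the theory for closed surfaces. Holomorphic quadratic differentials take the place of seeds. The charts are completed quantum tori, and the walls are dense.

\subsection{Main results}

Let $\Sigma$ be a closed connected oriented surface of genus $g\geq2$. Put $R=\Z[A^{\pm1/2}]$ and $t=A^2$, and let $\Sk(\Sigma)$ be the Kauffman bracket skein algebra over $R$. A \textbf{multicurve} is a sum $\lambda=\sum k_j\gamma_j$, where $k_j\in\Z_{>0}$ and the $\gamma_j$ are disjoint, pairwise non-isotopic, essential simple closed curves. Its \textbf{bracelet} is $T_\lambda=\prod_jT_{k_j}(\gamma_j)$, where $T_k(w+w^{-1})=w^k+w^{-k}$. The bracelets form a basis of $\Sk(\Sigma)$.

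By a \textbf{flat structure} $\varphi$ we mean a complex structure on $\Sigma$ with a holomorphic quadratic differential whose zeros are simple. It is \textbf{saddle-free} if it has no horizontal saddle connection. Let $B$ be the set of zeros, and let $\tilde\Sigma$ be the double cover on which $\sqrt\varphi=dx+i\,dy$ is defined. Let $\Gamma\subset H_1(\tilde\Sigma,\Z)$ be the lattice of classes of anti-invariant cycles avoiding $B$. Write $\la\cdot,\cdot\ra$ for half the intersection form, which is integral and nondegenerate on $\Gamma$, and set
\[
\nu(m)=\tfrac12\int_m dx,\qquad \theta(m)=\tfrac12\int_m dy.
\]
The algebra $\widehat{\mathbb T}_\varphi$ consists of the sums $\sum_{m\in\Gamma}c_mz^m$, with $c_m\in R$, that have finitely many terms with $\nu(m)\leq M$ for each $M$. Its product is $z^mz^{m'}=A^{\la m,m'\ra}z^{m+m'}$.

Now fix a vertical measured foliation $\cG$ which is uniquely ergodic and has no saddle connections. The flat structures with this vertical foliation are parametrized by the half-space
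\[
\cH=\{Q\in\Gamma\otimes\R:\nu(Q)<0\},
\]
and also by their horizontal foliations $\cF_Q$, cf.\ \S\ref{halfspace}. Each nonempty multicurve $\lambda$ is $\cF_{p_\lambda}$ for a unique point $p_\lambda\in\Gamma\cap\cH$. In \S\ref{walls} we define a scattering diagram $\mathfrak D$ in $\cH$. A horizontal saddle connection with distinct endpoints contributes a quantum dilogarithm, and a horizontal cylinder contributes a plethystic exponential with multiplicity $t+t^{-1}$.

\begin{thm}\label{main}
For every saddle-free $\varphi$ there is an injective algebra homomorphism $\Tr_\varphi\colon\Sk(\Sigma)\to\widehat{\mathbb T}_\varphi$. These maps have the following properties.
\begin{enumerate}
\item For every generic path from $Q$ to $Q'$ in $\cH$, the path-ordered product of $\mathfrak D$ carries $\Tr_Q$ to $\Tr_{Q'}$.
\item The scattering diagram $\mathfrak D$ is consistent.
\item For generic $Q\in\cH$, $\lambda\neq\emptyset$ and $m\in\Gamma\cap\cH$, the coefficient of $z^m$ in $\Tr_Q(T_\lambda)$ is the weighted count of broken lines with ends $(p_\lambda,Q)$ and final exponent $m$. There are finitely many such lines.
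\end{enumerate}
\end{thm}

Part (3) concerns exponents in $\cH$. Any given nonzero exponent can be moved there by changing $\cG$, without changing its coefficient, cf.\ \S\ref{proofs}.

As in \cite{DM}, a Laurent polynomial has \textbf{Lefschetz type} if it is a sum of polynomials $[n]_t=(t^n-t^{-n})/(t-t^{-1})$ with $n\geq1$, that is, a character of $SL_2$. A nonzero skein $f$ is \textbf{universally positive} if all coefficients of all the $\Tr_\varphi(f)$ lie in $\Z_{\geq0}[A^{\pm1/2}]$. It is \textbf{atomic} if, in addition, it is not a sum of two universally positive elements.

\begin{thm}\label{main2}
\begin{enumerate}
\item For every saddle-free $\varphi$ and every $\lambda$, all coefficients of $\Tr_\varphi(T_\lambda)$ have Lefschetz type.
\item Up to powers of $A^{1/2}$, the atomic elements of $\Sk(\Sigma)$ are exactly the bracelets.
\item The coefficient of $T_\lambda$ in $T_{\lambda_1}T_{\lambda_2}$ is a coefficient of $\Tr_\varphi(T_{\lambda_1})\Tr_\varphi(T_{\lambda_2})$ for suitable $\varphi$. In particular it lies in $\Z_{\geq0}[A^{\pm1}]$.
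\end{enumerate}
\end{thm}

\subsection{Context}

Theorem \ref{main}(1) and Theorem \ref{main2}(1) are, for closed curves in type $A_1$, the framed wall-crossing formula and the strong positivity conjecture of \cite{GMN}. The second is also the closed surface counterpart of the Lefschetz conjecture of \cite{DM}. Theorem \ref{main}(3) is the counterpart of the main theorem of \cite{MQ}.

Theorem \ref{main2}(3) is the closed case of Thurston's conjecture \cite[Conj.~4.20]{Thu}. Thurston proved its classical limit. Earlier quantum cases are the torus \cite{FG}, the four-punctured sphere and once-punctured torus \cite{Bou}, and surfaces with boundary \cite{MQ}. Queffelec \cite{Que} proved positivity of a different basis, the bands basis.

The wall multiplicities are the refined Donaldson--Thomas invariants of quadratic differentials, due to Bridgeland--Smith \cite{BS} in the meromorphic case and to Haiden \cite{Hai} in the holomorphic case. Theorem \ref{main}(2) is the Kontsevich--Soibelman formula \cite{KS} for these invariants. That formula is known from \cite{Hai}; here it is derived without a category.

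Our trace extends the one that Bonahon and Wong \cite{BW} attach to a triangulation, whose positivity on bracelets was proved in \cite{CKKO}. We use L\^e's local form of it \cite{Le,CL}. The idea of summing over lifts to $\tilde\Sigma$, with jumps joined along leaves, comes from $q$-nonabelianization \cite{Gab,NY,KQ}. Related constructions for pants decompositions appear in \cite{DS,HM}. The computations in \S\ref{wc} are quantum forms of the flip and the juggle of \cite{GMN1}.

We treat only $SL_2$. We make no claim about higher rank, or about the conjectures of \cite{DM} for general cluster algebras.

\subsection{Logical structure of the paper}

In \S\ref{scat} we define $\mathfrak D$ and state two results on traces, Propositions \ref{trace} and \ref{cross}. The main theorems are deduced from them in \S\ref{broken}. The two propositions are proved in \S\ref{construct} and \S\ref{wc}, which do not use \S\ref{broken}.

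\section{The scattering diagram of a closed surface}\label{scat}

\subsection{Conventions}

We draw an anti-invariant chain on $\tilde\Sigma$ as an ordinary chain in a flat chart of $\Sigma$. Rotating the chart by $\pi$ reverses the chain. So it makes intrinsic sense for a horizontal segment to \emph{point right}, and for a transverse arc to \emph{point up}. A crossing of the two contributes $\la\text{right},\text{up}\ra=1$.

Three horizontal prongs leave each zero. When they point right, their lifts are three lines crossing transversally. The local model $x+iy=w^3$ shows that the zero contributes
\begin{equation}\label{prong}
\la\rho,\rho'\ra=\tfrac12\qquad\text{if $\rho'$ is the next prong clockwise from $\rho$.}
\end{equation}
For a horizontal saddle connection $e$, let $\hat e$ be its class, pointing right. For a horizontal cylinder $C$, let $\hat C$ be the class of its core, pointing right. Both $2\hat e$ and $\hat C$ lie in $\Gamma$ and have $\nu>0$. Moreover $\la\hat e,m\ra\in\Z$ for $m\in\Gamma$.

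\subsection{The half-space}\label{halfspace}

Let $\cG$ be as in the introduction. The flat structures with vertical foliation $\cG$, taken up to isotopy, share $\tilde\Sigma$, $\Gamma$ and $\nu$. We use two known parametrizations of this set.
\begin{itemize}
\item Taking the horizontal foliation is a homeomorphism onto $\mathcal{MF}(\Sigma)\setminus\R_{\geq0}\cG$, by \cite{GM}.
\item Taking the vector $Q$ with $\theta=\la\cdot,Q\ra$ is a homeomorphism onto $\cH$. This is Thurston's shear parametrization, cf.\ \cite{Bon,Mir,CF}.
\end{itemize}
The area is $-\nu(Q)=i(\cF_Q,\cG)$. Points near a given one are obtained by adding to $dy$ a small closed anti-invariant form that vanishes near $B$.

If $p\in\Gamma\cap\cH$, then $dy$ has integral periods. So the surface is a union of horizontal cylinders $C_i$, of heights $h_i$, and
\begin{equation}\label{integral}
p=-\sum h_i\hat C_i.
\end{equation}
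The same formula shows that $p_\lambda\in\Gamma$. We set $p_\emptyset=0$.

A point of $\cH$ is \textbf{generic} if it lies on no rational hyperplane, and \textbf{general} if it lies on at most one. Generic points are saddle-free. A \textbf{generic path} is a piecewise linear path with generic vertices, all of whose points are general.

\subsection{Walls}\label{walls}

At a general point, the classes of all horizontal saddle connections are positive multiples of one another. The resulting configurations are a case of the classification in \cite{MZ}. We give a direct proof of what we need.

\begin{lem}\label{config}
At a general point, each component of the union $G$ of the horizontal saddle connections is one of the following: a single non-closed edge, a loop, or a cycle of two edges. A component of the last two kinds bounds a cylinder on exactly one side.
\end{lem}

\begin{proof}
Call a component $S$ of $\Sigma\setminus G$ orientable if $\tilde\Sigma$ is trivial over it. A relation among the classes $\hat e$ is the boundary of an anti-invariant $2$-chain, and such a chain is supported on orientable components. Hence the number of edges exceeds the number of orientable components by at most one.

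Give each boundary circle of an orientable $S$ the weight $1/\#\pi_0(\partial S)$, and give all other boundary circles weight $0$. Along $\partial S$, the form $dx$ changes sign exactly at corners of angle $2\pi$, and $\int_{\partial S}dx=0$. So a circle with an odd number of such corners has weight $0$. A circle with none has weight at most $\frac12$.

Consider a component of $G$ with $E$ edges and $V$ vertices, of which $V_k$ have valence $k$. It has at most $2-V+E$ boundary circles, and $V_2$ corners of angle $2\pi$. If $d$ is $E$ minus the weights of its circles, then
\[
d\geq E-\tfrac12(2-V+E)-\tfrac14V_2=\tfrac34(V_1+V_2)+\tfrac54V_3-1.
\]
For $V=1$ the component is a loop, and one sees directly that $d\geq\frac12$. Thus $d\geq\frac12$ always, while $\sum d\leq1$. This forces $V\leq2$ and $V_3\leq1$.

Two unwanted graphs remain. A loop with a tail has $d\geq1$, and the cylinder bounded by its loop ends on a second component, so it is excluded. A two-edge cycle with its $2\pi$ corners on opposite sides has $d=2$, so it is excluded too. Finally, a boundary circle bounds a cylinder exactly when all its corners have angle $\pi$.
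\end{proof}

For $n\geq0$ put
\[
\phi_n(y)=\prod_{j=1}^n(1+t^{n+1-2j}y),\qquad
\psi_n(y)=\frac1{\phi_n(-ty)\,\phi_n(-t^{-1}y)},
\]
and set $\phi_{-n}=\phi_n^{-1}$, $\psi_{-n}=\psi_n^{-1}$. Let $V_n$ be the irreducible representation of $SL_2$ of dimension $n$. For $n\geq0$, the coefficients of $\phi_n$ and $\psi_n$ are the characters of $\bigwedge^rV_n$ and $\operatorname{Sym}^r(V_2\otimes V_n)$. So they have Lefschetz type. For all integers $n,n'$ we have
\begin{equation}\label{cocycle}
\phi_{n+n'}(y)=\phi_n(t^{n'}y)\,\phi_{n'}(t^{-n}y),
\end{equation}
and likewise for $\psi$.

Write $z^m*y_e^r=z^{m+2r\hat e}$ and $z^m*y_C^r=z^{m+2r\hat C}$. By \eqref{cocycle}, the rules
\[
K_e(z^m)=z^m*\phi_{\la\hat e,m\ra}(y_e),\qquad
K_C(z^m)=z^m*\psi_{\la\hat C,m\ra}(y_C)
\]
define continuous algebra automorphisms. In the notation of \cite{DM}, they are conjugation by $\mathbb E(-z^{2\hat e})$ and by $\mathbb E(-[2]_tz^{2\hat C})$.

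The scattering diagram $\mathfrak D$ assigns to each general point $P$ the commuting product
\[
K_P=\prod_eK_e\prod_CK_C,
\]
taken over the non-closed horizontal saddle connections and the horizontal cylinders at $P$. If $P$ is not saddle-free we call it a \textbf{wall point}. Its \textbf{positive side} is where $\la\hat e,\cdot\ra>0$ for the horizontal saddle connections $e$ at $P$.

The \textbf{path-ordered product} along a generic path applies $K_P$ on crossing from the positive side to the negative side, and $K_P^{-1}$ on crossing the other way. It converges, because a compact family of flat structures has finitely many classes of saddle connections of bounded length. \textbf{Consistency} means that it is the identity for closed paths.

\subsection{Two results on traces}

An \textbf{exponent} of a series is a class whose coefficient is nonzero.

\begin{prop}\label{trace}
For every saddle-free $\varphi$ there is an algebra homomorphism $\Tr_\varphi\colon\Sk(\Sigma)\to\widehat{\mathbb T}_\varphi$. Its coefficients are unchanged by shearing $x\mapsto x+\sigma y$ and by rescaling $y$. Each essential simple closed curve $\gamma$ has a class $[\gamma]=[\gamma]_\varphi\in\Gamma$ such that the following hold, where $[\lambda]=\sum k_j[\gamma_j]$.
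\begin{enumerate}
\item[(a)] For each skein $f$, the function $\nu$ is bounded below on the exponents of $\Tr_Q(f)$, uniformly in $Q\in\cH$.
\item[(b)] The classes $[\gamma_j]$ of the components of a multicurve are linearly independent and pairwise orthogonal, and
\[
\Tr_\varphi(T_\lambda)=\prod_j\bigl(z^{k_j[\gamma_j]}+z^{-k_j[\gamma_j]}\bigr)+\bigl(\text{terms $z^m$ with $\la m,[\lambda]\ra>0$}\bigr).
\]
\item[(c)] We have $i(\lambda,\cF_{Q'})=\la[\lambda]_Q,Q'\ra$ for $Q'$ near $Q$. The class $[\lambda]_Q$ takes finitely many values on any compact subset of $\cH$. If $\gamma$ is the core of a flat cylinder, then $[\gamma]$ is the class of that core, pointing up.
\end{enumerate}
\end{prop}

\begin{prop}\label{cross}
Let $P\in\cH$ be saddle-free or a wall point, let $f\in\Sk(\Sigma)$, and let $M\in\R$. On some neighborhood of $P$ the following holds modulo terms with $\nu>M$.
\begin{enumerate}
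\item If $P$ is saddle-free, then $\Tr_Q(f)\equiv\Tr_P(f)$ for all saddle-free $Q$.
\item If $P$ is a wall point, then $\Tr_{Q_-}(f)\equiv K_P\Tr_{Q_+}(f)$ for all saddle-free $Q_+$ and $Q_-$ on its positive and negative sides.
\end{enumerate}
\end{prop}

\section{Broken lines and theta bases}\label{broken}

\subsection{Definitions}

We follow \cite{GHKK,DM}. Let $P$ be a wall point, and suppose that $\epsilon=\operatorname{sgn}\la\hat e,m'\ra$ is nonzero. Let $b_P(m',m)$ be the coefficient of $z^m$ in $K_P^\epsilon(z^{m'})$. It has Lefschetz type.

A \textbf{broken line} with ends $(p,Q)$ is a path $(-\infty,0]\to\cH$ ending at $Q$ and made of finitely many straight segments. The segments have velocities $-m_0,\dots,-m_k$, where $m_0=p$ and all $m_i$ lie in $\Gamma\cap\cH$. The path bends at wall points $P_1,\dots,P_k$, crossing each wall transversally, and $m_i\neq m_{i-1}$. Its \textbf{final exponent} is $m_k$. Its \textbf{weight} is $\prod b_{P_i}(m_{i-1},m_i)$, which we require to be nonzero.

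Write $c_{\lambda,m}(Q)$ for the coefficient of $z^m$ in $\Tr_Q(T_\lambda)$.

\subsection{Coefficients near an integral point}

\begin{lem}\label{extract}
Let $p\in\Gamma\cap\cH$ and let $\lambda$ be a multicurve. Then $c_{\lambda,p}(Q)=\delta_{p,p_\lambda}$ for all saddle-free $Q$ close enough to $p$. Also $c_{\lambda,0}(Q)=\delta_{\lambda,\emptyset}$ for all saddle-free $Q$.
\end{lem}

\begin{proof}
The last statement is immediate from Proposition \ref{trace}(b).

By Proposition \ref{trace}(c), only finitely many classes $[\lambda]_Q$ occur near $p$. Continuity of the intersection number then gives
\[
\la[\lambda]_Q,p\ra=i(\lambda,\cF_p)\geq0
\]
for $Q$ close to $p$. So $p$ is not among the exponents with $\la m,[\lambda]\ra>0$. Hence $c_{\lambda,p}(Q)$ is the number of ways to write $p=\sum\pm k_j[\gamma_j]$, and it vanishes unless $i(\lambda,\cF_p)=0$.

Suppose that $i(\lambda,\cF_p)=0$. The cylinders in \eqref{integral} persist at $Q$, so their cores $\mu_i$ satisfy $[\mu_i]_Q=\pm\hat C_i$. The curves $\gamma_j$ and $\mu_i$ together form a multicurve, so the distinct ones among them have independent classes. Therefore $p=\sum\pm k_j[\gamma_j]$ has a solution exactly when $\lambda=\sum h_i\mu_i$, and the solution is then unique.
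\end{proof}

\subsection{The recursion}

\begin{prop}\label{theta}
Let $Q$ be generic, $\lambda\neq\emptyset$ and $m\in\Gamma\cap\cH$. Then there are finitely many broken lines with ends $(p_\lambda,Q)$ and final exponent $m$, and $c_{\lambda,m}(Q)$ is the sum of their weights.
\end{prop}

\begin{proof}
We drop $\lambda$ from the notation. The ray $Q_s=Q+sm$, $s\geq0$, stays in $\cH$. All its points are general, and all but countably many are generic. It is transverse to every rational hyperplane that it meets.

By Proposition \ref{cross} and compactness, $c_m(Q_s)$ is a step function with finitely many jumps in each bounded interval.\footnote{It is evaluated only at saddle-free points.} Since $Q_s/s\to m$, Lemma \ref{extract} shows that it equals $\delta_{m,p_\lambda}$ for large $s$. At a wall point $P=Q_s$, Proposition \ref{cross} gives
\begin{equation}\label{rec}
c_m(Q_{s-})=c_m(Q_{s+})+\sum_{m'\neq m}b_P(m',m)\,c_{m'}(P+\varepsilon m').
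\end{equation}
Here $\varepsilon>0$ is small and is chosen to make the points $P+\varepsilon m'$ generic. Each $m'$ has $\nu(m')<\nu(m)$, so $m'\in\cH$, and the sum is finite by Proposition \ref{trace}(a).

We must show that iterating \eqref{rec} terminates. This is not automatic, since $\nu(\hat e)$ has no evident lower bound over all of $\cH$. Put $h(Q')=i(\lambda,\cF_{Q'})$, and choose $L$ such that the open cone
\[
\cK=\{Q'\in\cH:h(Q')<L\,|\nu(Q')|\}
\]
contains $Q$. We have $|\nu(Q')|=i(\cF_{Q'},\cG)$ and $i(\lambda,\cG)>0$. So the foliations in $\cK$ stay projectively away from $\cG$, and $\cK$ is relatively compact in $\cH$ up to scaling. Scaling does not change horizontal lengths. Thus there is an $\eta>0$ such that $\nu(m')\leq\nu(m)-\eta$ in \eqref{rec} whenever $P\in\cK$.

Wherever $c_m(Q_s)\neq0$, Proposition \ref{trace}(b) and (c) give
\[
\frac{d}{ds}h(Q_s)=\la[\lambda]_{Q_s},m\ra\leq0.
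\]
Now $h$ is continuous, only countably many $Q_s$ fail to be saddle-free, and $|\nu(Q_s)|$ increases. So a ray starting in $\cK$ stays there as long as its coefficient is nonzero.

Sum \eqref{rec} until the coefficient first vanishes, or to infinity if it never does. This expresses $c_m(Q)$ through coefficients at points of $\cK$ whose exponents have $\nu$ smaller by at least $\eta$. By Proposition \ref{trace}(a) and induction, $c_m(Q)$ has Lefschetz type.

This holds for all generic $Q$ and all $m\in\Gamma\cap\cH$, so every term of \eqref{rec} is nonnegative. Hence no term contributes after the coefficient has vanished. The iteration of \eqref{rec} is therefore finite, and it writes $c_m(Q)$ as a sum of weights of broken lines. Conversely, let a broken line have initial exponent $p_\lambda$. By nonnegativity and \eqref{rec}, the coefficient $c_{m_i}$ is nonzero along its $i$th segment. So every such line appears in the iteration, exactly once.
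\end{proof}

\subsection{Proofs of the main theorems}\label{proofs}

Let $\varphi$ be saddle-free. For almost every $\sigma$, the shear $x\mapsto x+\sigma y$ makes the vertical foliation uniquely ergodic and free of saddle connections \cite{KMS}. The shear does not change the coefficients of the trace. So we may assume that $\varphi$ lies in some $\cH$. By Proposition \ref{cross}(1), when studying a given coefficient we may also assume that $\varphi$ is generic.

If $m\neq0$, genericity gives $\theta(m)\neq0$. A further shear replaces $\nu(m)$ by $\nu(m)+\sigma\theta(m)$ and preserves genericity. So we may arrange that $m\in\cH$.

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) follows from Proposition \ref{cross}, Proposition \ref{trace}(a) and compactness of the path. Part (3) is Proposition \ref{theta}.

Every bend increases $\nu$. Hence
\begin{equation}\label{pointed}
\Tr_Q(T_\lambda)=z^{p_\lambda}+(\text{terms with larger }\nu).
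\end{equation}
The points $p_\lambda$ are distinct, so the trace is injective.

For (2), let $K$ be the path-ordered product of a closed generic path based at $Q$. By (1), it fixes each $\Tr_Q(T_\lambda)$. Suppose that $K\neq1$. The part of $K-1$ that raises $\nu$ by the least amount is a nonzero derivation $\partial$, and \eqref{pointed} gives $\partial z^{p_\lambda}=0$. By \eqref{integral}, every point of $\Gamma\cap\cH$ is a positive real combination of points $p_\lambda$, so these generate a sublattice of finite index. If $\partial z^m=\sum_va_vz^{m+v}$, then $\partial z^{km}=\sum_va_vu_vz^{km+v}$, where each $u_v$ is a sum of $k$ powers of $A$. So $\partial z^{km}=0$ implies $\partial z^m=0$. Thus $\partial=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Lefschetz type is preserved by sums and products. So (1) follows from Proposition \ref{theta} and the reduction above. The constant term is given by Lemma \ref{extract}.

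Let $f=\sum a_\mu T_\mu$ be any skein. By Lemma \ref{extract}, $a_\lambda$ is the coefficient of $z^{p_\lambda}$ in $\Tr_Q(f)$ for $Q$ close to $p_\lambda$, or for any $Q$ if $\lambda=\emptyset$. Taking $f=T_{\lambda_1}T_{\lambda_2}$ proves (3). The same observation, with (1), shows that the universally positive elements are the nonzero combinations of bracelets with coefficients in $\Z_{\geq0}[A^{\pm1/2}]$. This proves (2).
\end{proof}

\section{Construction of the quantum trace}\label{construct}

In this section we prove Proposition \ref{trace}.

\subsection{Bigons and triangles}

Let $U$ be an ideal bigon or triangle. A \textbf{stated diagram} in $U$ is a tangle diagram together with a height order on the endpoints on each side and a sign $s_u=\pm1$ at each endpoint $u$. These span the stated skein algebra of $U$, in which the Kauffman relations hold. The product $D_1D_2$ stacks $D_1$ above $D_2$.

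We use the following facts from \cite{Le,CL}, where (S3) originates in \cite{BW}.\footnote{Conventions in the literature differ by reflections and by exchanging the two signs. The statements here fix ours.} The algebra is graded by the sum of the signs on each side, and it is generated by stated arcs joining distinct sides.
\begin{itemize}
\item[(S1)] Cutting along an ideal arc, with any height order on the cut, and summing over all signs on the cut, is an algebra homomorphism.
\item[(S2)] The bigon algebra has a homomorphism to $R$ that sends the arc with signs $s,s'$ to $\delta_{s,s'}$. Cutting off a bigon and applying this homomorphism is the identity.
\item[(S3)] Number the sides of the triangle counterclockwise by $\Z/3$. Let $X^kX^l=A^{\beta(k,l)}X^{k+l}$, where $\beta$ is the skew form on $\Z^3$ with $\beta(\mathbf e_i,\mathbf e_{i+1})=-\frac12$. There is a homomorphism that sends the arc with signs $s,s'$ on sides $i,i+1$ to $X^{s\mathbf e_i+s'\mathbf e_{i+1}}$, except that $(s,s')=(+,-)$ is sent to $0$.
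\item[(S4)] Draw a side at the top of the page. Take two endpoints on it that are consecutive in height, with signs $s$ on the left and $s'$ on the right. Write $D_l$ or $D_r$ according to which of them is higher. Then $D_r(s,s')=A^{-ss'}D_l(s,s')$, except that
\[
D_r(-,+)=A\,D_l(-,+)+(A^{-1}-A^3)D_l(+,-).
\]
\end{itemize}

A stated diagram $D$ maps to a scalar under (S2), or to a scalar times one monomial $X^k$ under (S3). Define $W(D)$ to be this scalar multiplied by
\[
A^{\frac12\sum\varepsilon(u,u')s_us_{u'}}.
\]
The sum is over unordered pairs of endpoints on a common side. We take $\varepsilon=1$ if the higher endpoint comes first counterclockwise along the side, and $\varepsilon=-1$ otherwise. The factors on the two copies of a cut cancel. So \emph{$W$ is computed by a state sum when a bigon is cut off}.

View the triangle as a neighborhood of a zero, with horizontal sides and with prongs running to the vertices. View the bigon as a flat rectangle with its vertical sides collapsed. The signs of $D$ then prescribe the boundary of an anti-invariant relative cycle, which points up at the endpoints with sign $+$. For the bigon this requires equal sums on the two sides, and otherwise $W(D)=0$. We claim that
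\begin{equation}\label{stack}
W(D_1D_2)=A^{\la D_1,D_2\ra}W(D_1)W(D_2),
\end{equation}
where the exponent is the pairing of these relative cycles.

Indeed, the triangle is covered by a hexagon, in which each endpoint contributes a diameter. Hence $\la D_1,D_2\ra=\frac12\sum(-1)^{v}s_us_{u'}$, summed over $u\in\partial D_1$ and $u'\in\partial D_2$. Here $v$ counts the vertices passed in going counterclockwise from $u$ to $u'$. Pairs on a common side account for $\varepsilon$, and the other pairs account for $\beta$. In the bigon, the pairs on opposite sides cancel.

Suppose that an arc disjoint from $D$ cuts off a vertex. Draw that vertex on the right. Let $D''$ be the part of $D$ that is cut off, viewed in a bigon, and let $D'$ be the rest. The \textbf{flux} across the arc is the sum of the signs of $D''$ at the top, minus their sum at the bottom.

\begin{lem}\label{flux}
If the flux is negative, then $W(D)=0$. If it is zero, then $W(D)=W(D')W(D'')$. This holds for all height orders.
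\end{lem}

\begin{proof}
First suppose that $D=D''D'$. For the bigon the claim follows from \eqref{stack}. For the triangle, $D''$ is a polynomial in the four stated arcs at one corner. Of these, (S3) kills the one of negative flux. So the image of $D''$ vanishes in negative flux. In flux zero only the two constant arcs contribute, and $W(D'')$ is the same as in the bigon. The two relative cycles can then be chosen disjoint, so \eqref{stack} gives the claim.

Any other height order is reached by exchanging heights between endpoints of $D'$ and endpoints of $D''$. By (S4), such an exchange either preserves $W$, or changes it by a multiple of $W$ of a diagram whose flux is smaller by $2$. Induction on the flux completes the proof.
\end{proof}

\subsection{The state sum}

Let $\varphi$ be saddle-free. Each leaf is then a metric tree: a line, or three infinite prongs joined at a zero.

Let $D$ be a smooth link diagram in $\Sigma\setminus B$ whose tangencies with the leaves are nondegenerate. To give an \textbf{ordering} of $D$, cut its parameter circles at finitely many points into intervals, orient these intervals, and arrange them in a sequence. This totally orders the remaining parameter points. Let $E$ be the finite set of zeros, crossings, tangencies and cut points. Let $N_M(E)$ be the set of points at distance at most $M$ from $E$ along leaves. It is a finite union of compact trees, and it meets $D$ in a finite set.

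A \textbf{box} is an embedded flat rectangle, or a union of three half-rectangles around a zero. We require its vertical sides to miss $D$ and its horizontal sides to miss $E$. Every compact subtree of a leaf whose endpoints miss $D\cup B$ thickens to a box. A box is a bigon or a triangle, and the ordering gives height orders on its sides.

A \textbf{state} $s$ is a function from the parameter circles to $\{\pm1\}$ with finitely many jumps. Given a leaf $\ell$, choose a compact subtree containing all points of $E$ and all jumps that lie on $\ell$. Let $W_\ell(s)$ be the value of $W$ on the part of $D$ in a sufficiently thin box around that subtree. By Lemma \ref{flux}, it does not depend on the subtree. It equals $1$ for all but finitely many leaves. Put $W(s)=\prod_\ell W_\ell(s)$.

Let $sD$ be the chain that points up where $s=+$ and down where $s=-$. If $W(s)\neq0$, there is a unique chain $c_s$ supported on leaves such that $sD+c_s$ is a cycle. Its multiplicities are the fluxes. They are even, so the cycle can be pushed off $B$ and has a class $[s]\in\Gamma$. They are nonnegative by Lemma \ref{flux}, so $c_s$ \emph{points right}. Call $\nu(c_s)$ the \textbf{mass} of $s$. Then
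\begin{equation}\label{bound}
\nu([s])\geq\nu(c_s)-\int_D|dx|.
\end{equation}

In a box that misses $E$, the diagram consists of transverse arcs, with the same height order at the top and the bottom. There $W$ vanishes unless the state is constant on each arc. By Lemma \ref{flux}, if $W(s)\neq0$ then every jump of $s$, and every point in the support of $c_s$, is joined to $E$ within that support. So for mass at most $M$ all of these lie in $N_M(E)$. There are finitely many such states, and we may define
\[
Z(D)=\sum_sW(s)z^{[s]}\in\widehat{\mathbb T}_\varphi.
\]

\begin{lem}\label{box}
Let $U_1,\dots,U_k$ be disjoint boxes whose interiors cover $N_M(E)$. Modulo terms with $\nu>M-\int_D|dx|$, we have
\[
Z(D)\equiv\sum_s\prod_iW(D\cap U_i,s)\,z^{[s]}.
\]
Here $s$ runs over the locally constant functions on the part of $D$ outside the boxes, and $[s]$ is obtained by closing up $sD$ inside the boxes.
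\end{lem}

\begin{proof}
Restrict the sum to states whose jumps and closing chains lie inside the boxes. This discards only states of mass greater than $M$. For the remaining states, Lemma \ref{flux} factors $W(s)$ over the components of leaves within the boxes. Slice each box horizontally between those components that meet $E$. Summing over the signs on the slices gives $W(D\cap U_i,s)$. The class $[s]$ does not depend on these signs, because each box is covered by disks in $\tilde\Sigma$.
\end{proof}

\subsection{Invariance}

The right side of Lemma \ref{box} depends only on three things: the arcs outside the boxes, the height orders on the sides of the boxes, and the Kauffman skein classes of the tangles inside. Moreover, boxes that work for a finite set $E$ also work for every set lying close to $E$. We use these two observations for each fixed $M$.

\emph{Ordering.} Interpolate between two orderings as follows. Take a growing initial segment of the second ordering, with its own order, and put it below the rest of $D$, which keeps the first ordering. At any given time, add the end of that segment to $E$. At nearby times the height orders on the sides of the boxes are unchanged. So $Z(D)$ is independent of the ordering.

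\emph{Isotopy.} At any time in a generic isotopy of $\Sigma$, the diagram has finitely many tangencies. They may be degenerate, and the diagram may pass through a zero. Boxes around $N_M(E)$ can still be chosen, and they work at all nearby times. The tangles in them change only by isotopy. So $Z(D)$ is an isotopy invariant.

\emph{Kauffman relations.} Perform these in a tiny disk inside one box, using orderings that agree outside that disk.

Thus $Z$ defines a linear map $\Tr_\varphi$ on $\Sk(\Sigma)$. For a product $D_1D_2$, order $D_1$ above $D_2$ and apply \eqref{stack} in each box. The cycles of $D_1$ and $D_2$ meet only inside the boxes, so the local exponents add up to the global pairing. Hence $\Tr_\varphi$ is an algebra homomorphism.

The weights and classes depend only on the horizontal leaves, which gives the invariance under shearing and rescaling. Part (a) of Proposition \ref{trace} follows from \eqref{bound}, since $dx$ is the same throughout $\cH$.

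\subsection{Transverse curves}

Every multicurve has a representative that avoids $B$ and is transverse to the leaves, cf.\ \cite[Expos\'e 5]{FLP}. We recall the argument, because we need a bound on its length.

A flat geodesic enters and leaves a zero through different sectors, so it can be pushed off to a transverse curve. Suppose that the resulting curves have double points. Then they contain an embedded monogon or bigon \cite{HS}. In the universal cover, a transverse arc meets each leaf at most once. So there are no monogons, and the two sides of a bigon cross the same leaves in the same order. Exchanging those sides and smoothing preserves transversality and removes double points. The total length stays arbitrarily close to that of the geodesics.

Let $\gamma$ be embedded and transverse, and let $[\gamma]$ be its class, pointing up. By Lemma \ref{flux}, the two constant states have weight $1$. Their classes are $\pm[\gamma]$. Since $\theta([s])=\int_\gamma s\,|dy|$, the class $[\gamma]$ is the unique exponent of $\Tr_\varphi(\gamma)$ that maximizes $\theta$. So it is independent of the representative.

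Transverse curves realize intersection numbers with the foliation, and transversality is an open condition. Cycles of bounded length have finitely many classes. This proves Proposition \ref{trace}(c).

For (b), take the $\gamma_j$ disjoint and transverse, so that their classes are orthogonal. Each complementary component has negative Euler characteristic. It therefore contains a zero, and its preimage in $\tilde\Sigma$ is connected. A relation among the $[\gamma_j]$ would be the boundary of a combination of these preimages. Such a boundary is both invariant and anti-invariant, hence zero. So the $[\gamma_j]$ are independent.

Let $s$ be a state of $\gamma_i$ with $W(s)\neq0$. A transverse push-off of $\gamma_j$ meets the cycle $s\gamma_i+c_s$ only along $c_s$, which points right. Hence $\la[s],[\gamma_j]\ra\geq0$. If $s$ has a jump, then $c_s$ is nonzero on at least one side of it. Pushing $\gamma_i$ off to that side gives $\la[s],[\gamma_i]\ra>0$. So in the polynomial $\prod T_{k_j}(\Tr_\varphi\gamma_j)$, every term involving a nonconstant state has $\la m,[\lambda]\ra>0$. The other terms add up to $\prod T_{k_j}(z^{[\gamma_j]}+z^{-[\gamma_j]})$. This proves (b), and completes the proof of Proposition \ref{trace}.\qed

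\section{Wall-crossing}\label{wc}

In this section we prove Proposition \ref{cross}. We may assume that $f$ is a diagram $D$ without crossings.

If $P$ is saddle-free, the boxes of Lemma \ref{box} persist under a small change of $dy$, after a slight adjustment of their horizontal sides. The tangles in them are unchanged. This proves part (1). From now on $P$ is a wall point.

\subsection{Reduction to a single arc}

We use Lemma \ref{config}. Call the saddle connections at $P$ \textbf{edges}, and call the other prongs at their endpoints \textbf{free}. Isotope $D$ so that it is transverse to all prongs and meets each cylinder in vertical arcs that cross it. Place its tangencies and cut points on regular leaves outside the cylinders.

Thicken $N_M(E)$ together with the cylinders. We obtain some boxes, and some further pieces which we call \textbf{patches}. A patch is a neighborhood of a single edge or of a closed cylinder, together with initial segments of the adjacent free prongs. It meets $D$ in disjoint transverse arcs, each of which crosses a free prong, a single edge, or a cylinder.

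Let $Q_\pm$ be close to $P$. The proof of Lemma \ref{box} expresses $\Tr_{Q_\pm}(D)$ through weights of boxes and state sums within the patches. The weights of the boxes are the same for $Q_+$ and $Q_-$.

Inside a patch, jumps occur only on the prongs of $Q_\pm$. The strands in a thin box around a zero are stacked corner arcs. So (S3) and \eqref{stack} give the following rules.
\begin{itemize}
\item Going up, a state may jump from $-$ to $+$ at a prong that runs to the right of its zero. It may jump from $+$ to $-$ at a prong that runs to the left.
\item Each jump is joined to the zero by a \textbf{chord}, which is the segment of the prong with multiplicity $2$.
\item The weight is $A^{\sum\la\xi,\xi'\ra}$, summed over pairs of corner arcs $\xi,\xi'$ at a common zero, with $\xi$ higher. Each corner arc is taken together with its chord.
\end{itemize}

Fix the signs at the ends of each arc $\alpha$ of the patch, and at the point where it meets the core, if it does. Up to any given mass, the relative classes of its states are $a_\alpha+\sum2r_e\hat e$ with $r_e\geq0$. The base class $a_\alpha$ is the same for $Q_+$ and $Q_-$. Record the state sum of $\alpha$ alone as a series $F_\alpha^\pm$ in the variables $y_e$. Here $y_C$ is the product of the $y_e$ over either boundary of $C$. We will show that
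\begin{equation}\label{local}
F^-_\alpha=F^+_\alpha\cdot\psi_{\la\hat C,a_\alpha\ra}(y_C)\prod_{e\text{ non-closed}}\phi_{\la\hat e,a_\alpha\ra}(y_e),
\end{equation}
where the factor $\psi$ is omitted if the patch has no cylinder.

This suffices. The arcs are totally ordered by height, and the classes $\hat e$ are mutually orthogonal. By the third rule, the state sum of the whole patch is a fixed power of $A$ times $\prod_\alpha F_\alpha^\pm$, where in the factor for $\alpha$ we substitute
\[
y_e\mapsto t^{\,\sum_{\alpha'<\alpha}\la\hat e,a_{\alpha'}\ra-\sum_{\alpha'>\alpha}\la\hat e,a_{\alpha'}\ra}\,y_e.
\]
By \eqref{cocycle}, the ratios \eqref{local} then multiply to the same expression for $\sum_\alpha a_\alpha$. The pairing of $\hat e$ or $\hat C$ with a global class is computed inside the patch. So the total ratio is the action of $K_P$.

It remains to check \eqref{local}. For $Q_+$, a leaf moving right drifts slowly down relative to the edges. For $Q_-$ it drifts up.

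\subsection{Saddle connections}

Let $\alpha$ cross a single edge $e$ that bounds no cylinder. For $Q_+$, it meets first the prong from the left end of $e$, and then the prong from the right end. For $Q_-$ the order is reversed. All weights are $1$. Listing the signs from bottom to top and using \eqref{prong}, we find
\[
\begin{array}{c|cccc}
&(+,+)&(-,+)&(+,-)&(-,-)\\\hline
F^+&1&1&1&1+y_e\\
F^-&1+y_e&1&1&1\\
\la\hat e,a_\alpha\ra&1&0&0&-1
\end{array}
\]
This is \eqref{local}.

Next let $\alpha$ cross a free prong $\rho$, in either kind of patch. If its two signs are equal, then $F^\pm=1$ and all pairings vanish. Otherwise it has one jump, and $a_\alpha$ contains the chord $2\rho$. Consider an end of an edge $e$ at the zero of $\rho$. The prong from the other end of $e$ continues alongside $\rho$ for exactly one of $Q_\pm$, and it then contributes a factor $1+y_e$. This happens for $Q_-$ if $\rho$ is the next prong clockwise from $e$, and for $Q_+$ otherwise. By \eqref{prong}, this end contributes $1$ and $-1$ respectively to $\la\hat e,a_\alpha\ra$. The two ends of a loop cancel, and $\la\hat C,a_\alpha\ra=0$. This is again \eqref{local}.

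\subsection{Cylinders}

Let $\alpha$ cross $C$, and draw the cylinder so that the ordering increases upward. Let $s$ be the sign at the core, so that $\la\hat C,a_\alpha\ra=s$. Chords of bounded length stay near the boundary of $C$. So $F^\pm_\alpha$ is the product of a bottom series and a top series.

Suppose that $\alpha$ enters with sign $s_0$ through the edge $e$, whose left end is $b$ and whose right end is $b'$. First let the bottom boundary have two edges $e,e'$. Write $y=y_e$ and $y'=y_{e'}$, and put
\[
\Theta_\pm=(1-t^{\pm1}y_C)^{-1}.
\]

For $Q_+$, the arc first meets the prong running right from $b$, just below $e$. It then meets the prongs running left from $b'$ and from $b$ alternately, as they spiral up the cylinder. Among these spiralling prongs there can be only one jump, from $+$ to $-$. If the jump comes after $n$ earlier crossings with the same prong, then its chord crosses $n$ lower strands of sign $+$. This gives the weight $t^n$. So the series for $(s_0,s)=(+,-)$ is $(1+y')\Theta_+$.

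For $(s_0,s)=(-,-)$ there is either no jump, or a jump below $e$ followed by a jump in the spiral. When both chords start at $b$, formula \eqref{prong} gives one more factor of $t$. The series is therefore
\[
1+(y+tyy')\Theta_+=(1+y)\Theta_+.
\]
Each of the other two cases has a single state, of weight $1$.

For $Q_-$, left and right are exchanged, as are the two signs, and $t$ becomes $t^{-1}$. Altogether the bottom series and the pairings are
\[
\begin{array}{c|cccc}
(s_0,s)&(+,+)&(-,+)&(+,-)&(-,-)\\\hline
Q_+&1&1&(1+y')\Theta_+&(1+y)\Theta_+\\
Q_-&(1+y)\Theta_-&(1+y')\Theta_-&1&1\\
\la\hat e,a_\alpha\ra&1&0&0&-1\\
\la\hat e',a_\alpha\ra&0&1&-1&0
\end{array}
\]
If the bottom boundary is a loop, there is only one spiralling prong. The two series computed above become $\Theta_+$ and $1+ty_C\Theta_+=\Theta_+$. So the first two rows hold with the factors $1+y$ and $1+y'$ deleted.

The top series is obtained by rotating the picture by $\pi$. This preserves the signs and the side of the wall. It reverses the ordering, and so exchanges $\Theta_+$ with $\Theta_-$.

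In the ratio $F^-_\alpha/F^+_\alpha$, the linear factors now give exactly the factors $\phi$ in \eqref{local}. What remains is $(\Theta_+\Theta_-)^s=\psi_s(y_C)$. This proves \eqref{local}, and with it Proposition \ref{cross}.\qed

\begin{thebibliography}{GHKK}

\bibitem[Bon]{Bon} F.~Bonahon, \emph{Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form}, Ann. Fac. Sci. Toulouse Math. \textbf{5} (1996).

\bibitem[BW]{BW} F.~Bonahon and H.~Wong, \emph{Quantum traces for representations of surface groups in $SL_2(\mathbb C)$}, Geom. Topol. \textbf{15} (2011).

\bibitem[Bou]{Bou} P.~Bousseau, \emph{Strong positivity for the skein algebras of the $4$-punctured sphere and of the $1$-punctured torus}, arXiv:2009.02266.

\bibitem[BS]{BS} T.~Bridgeland and I.~Smith, \emph{Quadratic differentials as stability conditions}, Publ. Math. IH\'ES \textbf{121} (2015).

\bibitem[CF]{CF} A.~Calderon and J.~Farre, \emph{Shear-shape cocycles for measured laminations and ergodic theory of the earthquake flow}, Geom. Topol. \textbf{28} (2024).

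\bibitem[CKKO]{CKKO} S.~Y.~Cho, H.~Kim, H.~K.~Kim and D.~Oh, \emph{Laurent positivity of quantized canonical bases for quantum cluster varieties from surfaces}, arXiv:1710.06217.

\bibitem[CL]{CL} F.~Costantino and T.~T.~Q.~L\^e, \emph{Stated skein algebras of surfaces}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem[DM]{DM} B.~Davison and T.~Mandel, \emph{Strong positivity for quantum theta bases of quantum cluster algebras}, Invent. Math. \textbf{226} (2021).

\bibitem[DS]{DS} R.~Detcherry and R.~Santharoubane, \emph{An embedding of skein algebras of surfaces into localized quantum tori from Dehn--Thurston coordinates}, Geom. Topol. \textbf{29} (2025).

\bibitem[FLP]{FLP} A.~Fathi, F.~Laudenbach and V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque \textbf{66--67} (1979).

\bibitem[FG]{FG} C.~Frohman and R.~Gelca, \emph{Skein modules and the noncommutative torus}, Trans. Amer. Math. Soc. \textbf{352} (2000).

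\bibitem[Gab]{Gab} M.~Gabella, \emph{Quantum holonomies from spectral networks and framed BPS states}, arXiv:1603.05258.

\bibitem[GMN1]{GMN1} D.~Gaiotto, G.~Moore and A.~Neitzke, \emph{Wall-crossing, Hitchin systems, and the WKB approximation}, Adv. Math. \textbf{234} (2013).

\bibitem[GMN2]{GMN} D.~Gaiotto, G.~Moore and A.~Neitzke, \emph{Framed BPS states}, Adv. Theor. Math. Phys. \textbf{17} (2013).

\bibitem[GM]{GM} F.~Gardiner and H.~Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. \textbf{16} (1991).

\bibitem[GHKK]{GHKK} M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem[Hai]{Hai} F.~Haiden, \emph{3-d Calabi--Yau categories for Teichm\"uller theory}, Duke Math. J. \textbf{173} (2024).

\bibitem[HS]{HS} J.~Hass and P.~Scott, \emph{Intersections of curves on surfaces}, Israel J. Math. \textbf{51} (1985).

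\bibitem[HM]{HM} L.~Hollands and S.~Murugesan, \emph{Liouville blocks from spectral networks, Part I}, arXiv:2604.25463.

\bibitem[KMS]{KMS} S.~Kerckhoff, H.~Masur and J.~Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. \textbf{124} (1986).

\bibitem[KS]{KS} M.~Kontsevich and Y.~Soibelman, \emph{Stability structures, motivic Donaldson--Thomas invariants and cluster transformations}, arXiv:0811.2435.

\bibitem[KQ]{KQ} J.~Korinman and A.~Quesney, \emph{The quantum trace as a quantum non-abelianization map}, arXiv:1907.01177.

\bibitem[L\^e]{Le} T.~T.~Q.~L\^e, \emph{Triangular decomposition of skein algebras}, Quantum Topol. \textbf{9} (2018).

\bibitem[MQ]{MQ} T.~Mandel and F.~Qin, \emph{Bracelets bases are theta bases}, arXiv:2301.11101.

\bibitem[MZ]{MZ} H.~Masur and A.~Zorich, \emph{Multiple saddle connections on flat surfaces and the principal boundary of the moduli spaces of quadratic differentials}, Geom. Funct. Anal. \textbf{18} (2008).

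\bibitem[Mir]{Mir} M.~Mirzakhani, \emph{Ergodic theory of the earthquake flow}, Int. Math. Res. Not. (2008).

\bibitem[NY]{NY} A.~Neitzke and F.~Yan, \emph{$q$-nonabelianization for line defects}, arXiv:2002.08382.

\bibitem[Que]{Que} H.~Queffelec, \emph{$\mathfrak{gl}_2$ foam functoriality and skein positivity}, arXiv:2209.08794.

\bibitem[Thu]{Thu} D.~Thurston, \emph{Positive basis for surface skein algebras}, Proc. Natl. Acad. Sci. USA \textbf{111} (2014).

\end{thebibliography}

\end{document}
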